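# Wang tilings and the stable four-genus of knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether the stable four-genus of a knot equals half its signature. This holds in both the smooth and the topological category. To each Wang tile we assign a knot, and we show that the signature bound is stably sharp on a balanced sum of these knots exactly when the multiplicities are the tile frequencies of a tiling. It follows that the stable four-genus need not be attained by any multiple of a knot, and that its unit ball need not be a polyhedron. The obstructions come from metacyclic covers.

## 1. Introduction

For a knot $K\subset S^3$, let $g_4(K)$ be the least genus of a smooth oriented surface in $B^4$ bounded by $K$. Let $g_4^{top}(K)$ be the locally flat analogue. The *stable four-genus*, introduced by Livingston [15], is
$$g_{st}(K)=\lim_{n\to\infty} g_4(nK)/n ,$$
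and $g_{st}^{top}$ is defined in the same way. Our aim is to show that these invariants can encode an arbitrary tiling problem.

In [16], Livingston studies the sets $\mathcal G_g(K_1,K_0)$ that record the numbers of minima and maxima in genus $g$ cobordisms. He bounds them for multiples of knots using cyclic and metacyclic covers, and asks which patterns can occur. The coarsest asymptotic feature of the sets $\mathcal G_g(nK,U)$ is the growth rate of the least $g$ for which they are nonempty. That rate is $g_{st}(K)$. We will see that it cannot be determined algorithmically.

Undecidability is familiar for four-manifolds themselves; see [10], and [7] for recent examples. Less is known when the input is a classical knot. The decidability of sliceness is open [18]. The four-ball Euler characteristic of links is NP-hard to compute [6], and the genus defects of Hopf arborescent links are decidable [5]. Gilmer [11] showed that Casson–Gordon invariants give genus bounds growing linearly under connected sum. This idea is developed in [3, 13, 15].

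**Summary of results.** Write $\sigma(K)$ for the signature, so that $\sigma(K)/2\le g_{st}^{top}(K)\le g_{st}(K)$.

**Theorem 6.3.** *There is an algorithm that converts a finite set $T$ of Wang tiles into a knot $K$ with the following properties.*

1. *If $T$ tiles the plane, then $g_{st}(K)=g_{st}^{top}(K)=\sigma(K)/2$.*
2. *If it does not, then $g_{st}(K)\ge g_{st}^{top}(K)>\sigma(K)/2$.*

*Hence no algorithm decides whether the stable four-genus of a knot, smooth or topological, equals half its signature.*

This comes from an exact description of the set on which the signature bound is sharp. A vector of tile multiplicities is *balanced* if each color occurs equally often on opposite sides.

**Theorem 6.1.** *Every tile set $T$ determines knots $K_t$, $t\in T$, of signature $6$, with the following property. For a balanced vector $x\ge 0$, the stable four-genus of $\sum x_tK_t$, in either category, equals $3\sum x_t$ if and only if $x$ is the frequency vector of a translation-invariant measure on tilings.*

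Two consequences concern the attainment of the limit and the shape of the unit ball, themes raised in [15]. Both hold in each category.

**Corollary 6.4.** *There is a knot $K$ with $g_4(nK)/n>g_{st}(K)$ for every $n\ge1$.*

**Corollary 6.5.** *There is a finite set of knots on whose span the unit ball of the stable four-genus is not a polyhedron.*

These results concern the exact value of the stable invariant. They do not settle whether $g_4$ itself is computable, or whether $g_{st}$ can be computed to within a given error.

Here is the idea. Each corner of a tile carries a genus one handle. When four corners meet in a tiling, a curve running over their four handles can be surgered, which lowers the genus by one. In the other direction, the bound from the ordinary signature is nearly sharp on an efficient surface. The metacyclic signatures then have almost no room, and they force the characters that extend over the surface to assemble the tiles.

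The cancellation of a knot against its mirror image in our construction is in the spirit of Cochran–Davis [4]. The recovery of a matching from weights in Section 5 is a one-sided, approximate relative of MacWilliams' extension theorem for codes [17].

## 2. Tile sets and the stable four-genus

### 2.1. The seminorm

The stable four-genus is homogeneous and subadditive, so it defines a seminorm on the concordance group tensored with $\mathbb Q$ [15]. On the span of finitely many knots it extends continuously to real coefficients. The same is true of $g_{st}^{top}$.

### 2.2. Frequencies and defects

A *tile set* is a finite family $T$ of unit squares with colored sides. Horizontal and vertical sides use disjoint sets of colors, and we number all the colors by distinct positive integers.

A *tiling* is a map $\mathbb Z^2\to T$ for which adjacent sides have equal colors. A *patch of size $R$* is such a map defined on an $R\times R$ square.

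For $x\in\mathbb R^T_{\ge0}$, put $|x|=\sum x_t$. We call $x$ *balanced* if every horizontal color has the same total weight on top sides as on bottom sides, and every vertical color has the same total weight on right sides as on left sides.

Let $\mathcal F(T)$ be the convex cone of vectors of the form
$$x_t=\nu\{\text{tilings with } t \text{ at the origin}\},$$
where $\nu$ is a finite translation-invariant Borel measure on the space of tilings. These vectors are balanced. Averaging a tiling over large squares shows that $\mathcal F(T)\ne\{0\}$ exactly when $T$ tiles the plane.

Now let $x$ be integral, and take a collection of tiles containing $x_t$ copies of each $t$. Given permutations $r,u$ of this collection, call a tile $\tau$ *defective* if one of the following holds:

- $ru(\tau)\ne ur(\tau)$;
- the right color of $\tau$ differs from the left color of $r(\tau)$;
- the top color of $\tau$ differs from the bottom color of $u(\tau)$.

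Let $\operatorname{def}(x)$ be the least possible number of defective tiles.

**Lemma 2.1.** *If $\operatorname{def}(x^k)/|x^k|\to0$ and $x^k/|x^k|\to x$, then $x\in\mathcal F(T)$. If $\operatorname{def}(x)=0$, then $x$ is a nonnegative combination of frequency vectors of doubly periodic tilings.*

*Proof.* Take optimal $r,u$ for $x^k$, choose $\tau$ uniformly, and consider the configuration $(i,j)\mapsto r^iu^j(\tau)$. A fixed word in $r,u$ carries $\tau$ to a defective tile with probability $\operatorname{def}(x^k)/|x^k|$.

Fix a finite window. With probability tending to one, the configuration obeys the matching rules on that window, and translating it there has the same effect as replacing $\tau$ by $r(\tau)$ or $u(\tau)$. So any weak limit is an invariant measure on tilings with frequency vector $x$.

If there are no defects, each orbit of $\langle r,u\rangle$ is a tiled torus. ∎

## 3. The knots $K_t$

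### 3.1. Building blocks

Put $p=53$ and $\zeta=e^{2\pi i/p}$. We write $\sigma_K(\omega)$ for the Levine–Tristram signature.

Let $P_m$ be a knot with Seifert matrix $\left(\begin{smallmatrix}1&1\\0&m\end{smallmatrix}\right)$. Its signature at $\omega$ is $2$ if $|1-\omega|>1/\sqrt m$, and $0$ if $|1-\omega|<1/\sqrt m$. Since $\frac1{10}<|1-\zeta|<\frac15<|1-\zeta^2|$, the knot $J=P_{100}\,\#-P_{25}$ satisfies
$$\sigma_J(\zeta^k)=\begin{cases}2&k\equiv\pm1 \pmod p,\\ 0&\text{otherwise.}\end{cases}\tag{1}$$

Assign the numbers $f=-21,\,1,\,4,\,16$ to the southwest, southeast, northeast and northwest corners of a tile, respectively. They sum to zero. We call the southwest corner the *leader* and the other three *followers*.

A *handle of type $f$* is a pair of bands, with cores $\alpha,\beta$, whose Seifert matrix is
$$V_f=\begin{pmatrix}pf&27\\26&p\end{pmatrix},\qquad V_f+V_f^{\mathsf T}=p\begin{pmatrix}2f&1\\1&2\end{pmatrix}.$$
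Consider the form $(1-\omega)V_f+(1-\bar\omega)V_f^{\mathsf T}$ at $\omega=-1$ and near $\omega=\pm i$. It is positive definite for a follower. For the leader its diagonal entries have opposite signs, so it has signature zero.

### 3.2. The surface of a patch

Place a patch in the plane $\mathbb R^2\subset S^2\subset S^3$, and choose a spanning tree of its grid graph. Let $D$ be the planar disk formed from small disks about the vertices and thin strips along the tree.

At each corner of each tile, attach to $D$ a handle of the appropriate type, as follows. The $\alpha$ band runs counterclockwise just inside the boundary of the quarter of the tile containing that corner. The $\beta$ band, and all the twisting needed to produce $V_f$, lie in a small ball near the corner. We use the same four handles in every tile.

To *infect* along an unknotted curve $\eta$ by a knot is to tie the strands passing through $\eta$ into that knot, with zero framing. Our curves miss the surface, so infection does not change the Seifert form. Fix positive integers $M$ and $W$, to be specified in Section 5. We make the following infections, in disjoint balls.

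* **Corners.** Tie the $\alpha$ band of each follower in $MJ$, and the $\alpha$ band of each leader in $-3MJ$. Tie every $\beta$ band in $4MJ$.
* **Sides.** Order the two corners of a side from left to right, or from bottom to top. Their $\alpha$ bands run in parallel between the midpoint of the side and the center of the tile. In a small ball meeting these two strips, fix an unknotted curve that links the first band once and the second band three times.
  * For a top or right side of color $c$, infect along this curve by $2^cWJ$.
  * For a bottom or left side of color $c$, insert the mirror image, in that side, of the configuration that a matching neighbor would carry.

Each infection curve $\eta$ thus has a *weight* $w_\eta$, and its companion has signature function $w_\eta\sigma_J$. The weight is $M$, $-3M$ or $4M$ at a corner. It is $2^cW$ on a top or right side, and $-2^cW$ on a bottom or left side.

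Let $K_t$ be the boundary of the resulting surface for the patch consisting of the single tile $t$. It has signature $6$. For integral $x\ge0$, let $K_x$ be the connected sum of $x_t$ copies of each $K_t$.

**Lemma 3.1.** *If a patch contains $x_t$ copies of each tile $t$, then its surface has boundary $K_x$.*

*Proof.* The complement of $D$ in $S^2$ is a disk. The grid edges outside the tree cut it into chambers, one for each tile and one unbounded.

Complete these cutting arcs by disjoint arcs in $D$. The resulting circles are the equators of disjoint $2$-spheres that miss the handles and meet the knot in two points each. So the knot is a connected sum, with one summand for each chamber.

The summand for a tile bounds the complement of its chamber in $S^2$, with the four infected handles of that tile attached. This description depends only on the tile. The unbounded chamber contributes an unknot. ∎

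### 3.3. Surfaces of small genus

**Theorem 3.2.** *If $x$ counts the tiles in a patch of size $R$, then $K_x$ bounds a smooth ribbon surface in $B^4$ of genus $3R^2+2R-1$.*

*Proof.* The surface $F$ of the patch has genus $4R^2$. For each of the $(R-1)^2$ interior vertices, take the simple closed curve on $F$ that runs in turn over the four $\alpha$ bands at that vertex. These curves are disjoint and homologically independent. The Seifert form vanishes on their span, because the four values of $f$ sum to zero.

Consider the link formed by these curves, ignoring the rest of $F$. Each component makes four thin excursions along the grid edges toward its vertex. Retract them. The link is then obtained from a planar unlink, with one circle about each interior vertex, by two kinds of insertion.

* Each component receives the local knot $3MJ\,\#-3MJ$.
* Where the components cross a grid edge, they pass through a string link followed by its mirror image. This uses the fact that the two colors on that edge agree. The string link has two strands, or one if the edge ends on the boundary of the patch.

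Each insertion is ribbon concordant to the trivial one. So the link is ribbon. Surgery on $F$ along ribbon disks for it gives a ribbon surface of genus $4R^2-(R-1)^2$. ∎

## 4. Constraints from metacyclic covers

### 4.1. Twisted signatures

Fix a transcendental unit complex number $\omega$, close enough to $i$ that the signature statements of Section 3.1 hold at $\pm\omega$.

Let $Y$ be the two-fold branched cover of a knot $K$, and let $\chi\colon H_1(Y)\to\mathbb Z/p$ be a character. The two-fold cover of the zero-surgery $S^3_0(K)$ has first homology $H_1(Y)\oplus\mathbb Z$. Take the character that is $\zeta^{\chi}$ on the first summand and sends the lifted square of the meridian to $\omega^2$. Inducing it gives a representation $\pi_1(S^3_0(K))\to U(2)$.

Let $\rho(K,\chi)$ be the Atiyah–Patodi–Singer invariant of this representation. It is the twisted signature, minus twice the ordinary signature, of a four-manifold over which the representation extends. Up to the additive term $\sigma(K)$, it is the signature at $\omega^2$ of the Casson–Gordon invariant $\tau(K,\chi)$; see [2, 9].

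We use three standard properties. The first holds because the representation splits when $\chi=0$. The other two are due to Gilmer and Litherland [12, 14].

1. $\rho(K,0)=\sigma_K(\omega)+\sigma_K(-\omega)$.
2. $\rho$ is additive under connected sum.
3. Infection by $J'$ along a null-homologous unknot $\eta$ adds $2\sigma_{J'}(\zeta^{\chi(\tilde\eta)})$, where $\tilde\eta$ is a lift of $\eta$.

The next result is Gilmer's [11]. He evaluates $\tau$ at $1$. We need the value at $\omega^2$, so we recall the argument.

**Proposition 4.1.** *Suppose that $K$ bounds a locally flat surface of genus $g$ in $B^4$, and that $H_1(Y;\mathbb F_p)$ has dimension $2N$. Then there is a space of $\mathbb Z/p$-valued characters of dimension at least $N-g$ on which the linking form vanishes and $|\rho(K,\chi)|\le4g$.*

*Proof.* Let $Z$ be the double cover of $B^4$ branched over the surface $\Sigma$. Then $b_1(Z)=0$ and $b_2(Z)=2g$.

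Put $P=\ker(H_1(Y)\to H_1(Z))=\partial H_2(Z,Y)$. By duality, $P^\perp$ is the image of the torsion subgroup of $H_2(Z,Y)$. So $P^\perp\subset P$, and $P/P^\perp$ is generated by $2g$ elements. Since $H_1(Y)/P$ is dual to $P^\perp$, the $p$-rank of $P^\perp$ is at least $N-g$.

The elements of $P^\perp$ killed by $p$ give the required characters. Each vanishes on $P$, so it extends to a character of $H_1(Z)$ of $p$-power order. The representation therefore extends over the exterior $X$ of $\Sigma$.

The deck transformation acts as $-1$ on $H_1(Z)$ and fixes the branch set. So the extended character vanishes on the branch set, and on $\Sigma\times S^1\subset\partial X$ the representation factors through the circle. We may therefore attach the product of a handlebody with $S^1$. This gives a manifold with boundary $S^3_0(K)$ and ordinary signature zero, and it does not change the twisted homology.

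The extended character has prime-power order and $\omega$ is transcendental. By the argument of [2, Lemma 4], the twisted $H_0$ and $H_1$ of $X$ vanish. Duality then shows that $H_3$ vanishes. The Euler characteristic of $X$ is $2g$, so the twisted $H_2$ has dimension $4g$. This bounds the twisted signature. For the foundations in the locally flat category, see [8]. ∎

### 4.2. The characters of $K_x$

Put $n=|x|$. Let $F$ be the boundary connected sum of the $n$ one-tile surfaces. Its symmetrized Seifert matrix is divisible by $p$. So the characters of $H_1(Y)$ correspond to the vectors
$$v=\sum_i(a_i\alpha_i+b_i\beta_i)\in H_1(F;\mathbb F_p),$$
where $i$ runs over the $4n$ corners.

The character of $v$ takes the value $\eta(v)=\operatorname{lk}(\eta,v)$ on a suitable lift of a curve $\eta$ that misses $F$. Up to signs, the infection curves give the linear forms $a_i$ and $b_i$, and the form $a_i\pm3a_j$ for a side with ordered corners $(i,j)$. Up to a unit, the linking form is
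$$q(v,v')=\sum_i\big(2f_ia_ia_i'+a_ib_i'+b_ia_i'+2b_ib_i'\big)\in\mathbb F_p .$$

Let $\operatorname{act}(v)$ be the number of tiles on which $v$ is nonzero, and put
$$\Phi(v)=\sum_{\eta\,:\,\eta(v)=\pm1}w_\eta .$$

Before infection, every tile gives the same knot $K^0$, and $\rho(K^0,0)=12$. Fix an integer $C_0\ge1$ such that $\rho(K^0,\chi)\ge12-4C_0$ for all $\chi$. This constant is independent of $T$, $M$ and $W$.

**Theorem 4.2.** *Suppose that $K_x$ bounds a locally flat surface of genus $3n+s$. Then $s\ge0$, and there is a subspace $\mathcal X\subset H_1(F;\mathbb F_p)$ of dimension at least $n-s$ on which $q$ vanishes and*
$$\Phi(v)\le C_0\operatorname{act}(v)+s.\tag{2}$$

*Proof.* Apply Proposition 4.1 with $N=4n$. By (1) and the three properties of $\rho$, every $v$ in the resulting subspace satisfies
$$12n-4C_0\operatorname{act}(v)+4\Phi(v)\le\rho(K_x,v)\le12n+4s .$$
This is (2). Taking $v=0$ gives $s\ge0$. ∎

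The essential feature of (2) is that $n$ does not appear in it. The tiles on which $v$ vanishes use up exactly their share of the genus.

## 5. From characters to tilings

Let $c_{\max}$ be the largest color, and set
$$W=11C_0,\qquad C_1=C_0+4\cdot2^{c_{\max}}W,\qquad M=64\,p\,C_1 .$$
Throughout this section $x$ is balanced and integral, and $s$ and $\mathcal X$ are as in Theorem 4.2. The symbol $O(s)$ denotes a quantity bounded in absolute value by $Cs$, where $C$ depends only on $T$.

Call the coordinates $a_i$ of the leaders *primary*, and all other coordinates *secondary*. Give the coordinate $a_i$ of a follower *size* $1$, and give each $b_i$ size $4$.

Let $\Psi(v)$ be the total size of the secondary coordinates of $v$ that equal $\pm1$, minus three times the number of primary coordinates that equal $\pm1$. The corner curves contribute $M\Psi(v)$ to $\Phi(v)$. The side curves of an active tile contribute at least $-(C_1-C_0)$. Hence
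$$M\Psi(v)\le C_1\operatorname{act}(v)+s\qquad(v\in\mathcal X).\tag{3}$$

### 5.1. Coordinates

**Lemma 5.1.** *There is a set $L$ of at least $n-2s$ leaders and a subspace $\mathcal Y\subset\mathcal X$ on which the forms $y_l=a_l$, $l\in L$, are a coordinate system. If $v\in\mathcal Y$ has $y_l=0$ for all $l\in L$ outside a subset $S$, then*
$$\operatorname{act}(v)\le5|S|+9s.\tag{4}$$

*Proof.* We will average (3) over subspaces. A nonzero linear form equals $\pm1$ with probability $2/p$, and $2M/p=128C_1$.

First take the subspace of $\mathcal X$ on which all primary coordinates vanish. Suppose that $d$ secondary coordinates are not identically zero on it. Averaging gives $128C_1d\le C_1d+s$, so $d\le s$. This subspace therefore has dimension at most $s$, and the primary coordinates have rank at least $n-2s$ on $\mathcal X$.

Let $L$ index a maximal independent set of primary coordinates, and let $\mathcal Y$ be a complement to their common kernel.

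Now take the subspace of $\mathcal Y$ supported on $S$, and suppose that $d$ secondary coordinates are not identically zero on it. Its vectors satisfy $\operatorname{act}(v)\le d+|S|+2s$. Averaging gives
$$128C_1(d-3|S|-6s)\le C_1(d+|S|+2s)+s .$$
So $d\le4|S|+7s$, which proves (4). ∎

From now on we regard every coordinate as a linear form in the $y_l$.

### 5.2. Vertices

A *vertex* is a set of four corners, one of each kind, whose leader $l$ lies in $L$ and all of which satisfy $a_i=\pm y_l$. Vertices with different leaders are disjoint.

**Lemma 5.2.** *There is a family of $n-O(s)$ disjoint vertices.*

*Proof. Step 1.* Call a secondary coordinate *bad* if it is neither zero nor of the form $\pm y_l$. Suppose there are $k$ bad coordinates. We show that $k=O(s)$.

Choose $S\subset L$ with $|S|\le2k$ so that every bad coordinate stays bad when the variables outside $S$ are set to zero. Choose the $y_l$, $l\in S$, independently and uniformly from $\mathbb F_p\setminus\{\pm1\}$, and set the other variables to zero.

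Each bad coordinate then equals $\pm1$ with probability at least $1/(2p)$. This is clear for a form $cy_l$ with $c\ne0,\pm1$. For a form involving two or more variables, fix all but two of them. At least $p-4$ of the $(p-2)^2$ remaining choices give the value $1$.

No leader in $L$ contributes to $\Psi$, and the other leaders contribute at least $-6s$. So (3) and (4) give $32C_1k\le10C_1k+O(s)$, and $k=O(s)$.

*Step 2.* Call $l\in L$ *overfull* if the secondary coordinates equal to $\pm y_l$ have total size at least $4$. Let $S$ be the set of overfull leaders. Set $y_l=1$ on $S$ and $y_l=0$ elsewhere. Then $\Psi\ge|S|-6s$, so
$$M|S|\le5C_1|S|+O(s).$$
Hence $|S|=O(s)$.

*Step 3.* Let $E$ consist of the corners that have a bad coordinate, together with the leaders outside $L$. Then $|E|=O(s)$.

Restrict $q$ to the subspace of $\mathcal Y$ on which the overfull variables vanish. There $b_i=0$ for every $i\notin E$. So the corners outside $E$ contribute the diagonal form $\sum_l2\phi_l\,y_ly_l'$, where $\phi_l$ is the sum of the $f_i$ over the corners $i\notin E$ with $a_i=\pm y_l$. The corners in $E$ contribute a form of rank at most $2|E|$. Since $q$ vanishes, $\phi_l\equiv0\pmod p$ for all but $2|E|$ of the leaders that are not overfull.

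Take such a leader $l\notin E$. Let $n_1,n_2,n_3$ count the followers of the three kinds that occur in $\phi_l$. Then
$$n_1+n_2+n_3\le3,\qquad n_1+4n_2+16n_3\equiv21\pmod{53}.$$
The only solution is $n_1=n_2=n_3=1$. So $l$ is the leader of a vertex. ∎

### 5.3. Sides

Fix a family as in Lemma 5.2, and name its vertices by their leaders. Call a side of a tile *regular* if both of its corners lie in vertices of the family. All but $O(s)$ sides are regular.

If the first corner of a regular side lies in $l$ and the second in $l'$, then its infection curve has the form $\pm y_l\pm3y_{l'}$. When $l=l'$ this is $\pm2y_l$ or $\pm4y_l$. In either case the form determines the ordered pair $(l,l')$.

We consider these forms up to an overall sign. Let $w(\ell)$ be the total weight of the regular sides with form $\ell$. It is a multiple of $W$.

**Lemma 5.3.** *The number of forms $\ell$ with $w(\ell)\ne0$ is $O(s)$.*

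*Proof.* We first bound the number of forms with $w(\ell)>0$. Each vertex meets at most eight sides. So we can select a definite fraction of these forms, say $k$ of them, such that no two share a variable and no regular side joins variables of two different ones.

For each selected $\ell$, give its one or two variables values that make $\ell=1$. Set all remaining variables to zero. We can choose the values so that no regular side with a different form takes the value $\pm1$.

* Suppose that $\ell=y_l\pm3y_{l'}$ with $l\ne l'$. Up to sign, the other regular sides that involve these variables restrict to one of eleven forms. These are $cy_l$ and $cy_{l'}$ for $1\le c\le4$, the form $y_l\mp3y_{l'}$, and the two forms $y_{l'}\pm3y_l$. None is proportional to $\ell$. They exclude at most $22$ of the $53$ points on the line $\ell=1$.
* Suppose that $\ell=2y_l$ or $4y_l$. The other regular sides involving $y_l$ restrict to $\pm cy_l$, with $1\le c\le4$ and $cy_l\ne\ell$. None of these equals $\pm1$ when $\ell=1$.

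Let $v$ be the resulting vector, and compute $\Phi(v)$.

* The regular sides contribute at least $Wk$.
* The four curves on the $\alpha$ bands of a vertex contribute $0$ in total.
* The curves on the $\beta$ bands contribute nonnegatively.
* There are only $O(s)$ other curves.

By (2) and (4), it follows that $11C_0k\le10C_0k+O(s)$. So $k=O(s)$, and only $O(s)$ forms have $w(\ell)>0$.

Since $x$ is balanced, the weights of all the sides sum to zero. Therefore $\sum_\ell w(\ell)=O(s)$. The numbers $w(\ell)$ are bounded integers, so only $O(s)$ of them are negative. ∎

**Theorem 5.4.** *There is a constant $C$, depending only on $T$, such that every balanced integral $x\ge0$ satisfies*
$$\operatorname{def}(x)\le C\big(g_4^{top}(K_x)-3|x|\big).$$

*Proof.* Consider a form $\ell$ with $w(\ell)=0$. All sides with this form have their first corners in the same vertex. A vertex contains the first corner of exactly one top, one bottom, one left and one right side.

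The weights are $\pm2^cW$, and horizontal and vertical colors are distinct. By uniqueness of binary expansions, the sides with form $\ell$ therefore fall into pairs: a top side with a bottom side of the same color, or a right side with a left side of the same color. Corresponding corners of paired sides lie in the same vertex.

By Lemma 5.3, all but $O(s)$ sides are paired in this way. Let $r(\tau)$ be the tile paired with the right side of $\tau$, and let $u(\tau)$ be the tile paired with its top side. These maps are partial injections.

Suppose that $ru(\tau)$ and $ur(\tau)$ are both defined. The southwest corner of each lies in the vertex containing the northeast corner of $\tau$. A vertex has only one southwest corner, so $ru(\tau)=ur(\tau)$.

Extend $r$ and $u$ arbitrarily to permutations. Only $O(s)$ tiles are defective. ∎

## 6. The stable four-genus

### 6.1. Sharpness of the signature bound

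**Theorem 6.1.** *Let $x\in\mathbb R^T_{\ge0}$ be balanced. In either category, the stable four-genus of $\sum x_tK_t$ equals $3|x|$ if and only if $x\in\mathcal F(T)$.*

*Proof.* The signature gives the lower bound $3|x|$.

Suppose that $x$ comes from an invariant measure $\nu$. For a patch $P$ of size $R$, let $x_P$ be its vector of tile counts, and let $\nu(P)$ be the measure of the tilings that show $P$ in a fixed window. Then
$$R^2x=\sum_P\nu(P)\,x_P,\qquad \sum_P\nu(P)=|x| .$$
By Theorem 3.2 and convexity, the smooth stable genus is at most $(3+2/R)|x|$. Let $R\to\infty$.

Conversely, suppose that $x\ne0$ and that the topological stable genus equals $3|x|$. The balanced nonnegative vectors form a rational polyhedral cone. So there are balanced integral vectors $x^k\ge0$ with
$$x^k/|x^k|\to x/|x|,\qquad g_4^{top}(K_{x^k})/|x^k|\to3 .$$
Theorem 5.4 and Lemma 2.1 show that $x\in\mathcal F(T)$. ∎

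### 6.2. Fixing the frequencies

To obtain a single knot, we need a frequency vector that is known in advance.

**Lemma 6.2.** *From a nonempty tile set $T$ one can compute a tile set $T'$ and a balanced integral vector $x\ge 0$ for $T'$ with these properties.*

1. *$x\in\mathcal F(T')$ if and only if $T$ tiles the plane.*
2. *If $\operatorname{def}(kx)=0$ for some $k\ge1$, then $T$ has a doubly periodic tiling.*

*Proof.* Call the tiles of $T$ *old*. Using six new colors $\mathsf a,\dots,\mathsf f$, add the following tiles, with one $H_t$ and one $V_t$ for each $t\in T$.

| tile | left | right | bottom | top |
|---|---|---|---|---|
| $H_t$ | right color of $t$ | left color of $t$ | $\mathsf b$ | $\mathsf a$ |
| $V_t$ | $\mathsf d$ | $\mathsf c$ | top color of $t$ | bottom color of $t$ |
| $*$ | $\mathsf c$ | $\mathsf d$ | $\mathsf a$ | $\mathsf b$ |
| $H$ | $\mathsf e$ | $\mathsf e$ | $\mathsf a$ | $\mathsf b$ |
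| $V$ | $\mathsf c$ | $\mathsf d$ | $\mathsf f$ | $\mathsf f$ |

The four tiles $t,H_t,V_t,*$ tile a $2\times2$ torus. Write $Q_t=t+H_t+V_t+*$, and put
$$x=\sum_{t\in T}Q_t\;-\;*\;+\;H+V .$$
This vector is balanced.

Suppose that $T$ tiles the plane. Choose $y\in\mathcal F(T)$ with $|y|=1$. Then
$$x=y+\sum_t(1-y_t)Q_t+\Big(H+\sum_ty_tH_t\Big)+\Big(V+\sum_ty_tV_t\Big).$$
View $H_t$ as a directed edge from its left color to its right color. Since $y$ is balanced, $\sum y_tH_t$ is a nonnegative combination of directed cycles. Each cycle gives a periodic row, and such rows can alternate with rows of the tile $H$. So the third term lies in $\mathcal F(T')$. The fourth term is handled in the same way, using columns. Hence $x\in\mathcal F(T')$.

For the converse, consider an old tile in a $T'$-tiling whose right neighbor is new. That neighbor is some $H_t$, and the tile above $H_t$ is $*$ or $H$. The tile above the old tile is either old or some $V_{t'}$. Comparing the colors of these two upper tiles shows that they must be $V_{t'}$ and $*$.

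The same argument applies at each side and in both directions. So an old tile with one new neighbor has four new neighbors, and has $*$ in all four diagonal positions. If instead some old tile has only old neighbors, then the whole tiling is old, by connectedness.

Thus in any tiling that is not entirely old, every old tile has a $*$ to its northeast. But $x$ contains $|T|$ old tiles and only $|T|-1$ copies of $*$. So if $x\in\mathcal F(T')$, some tiling is entirely old. If $\operatorname{def}(kx)=0$, Lemma 2.1 shows that some doubly periodic tiling is entirely old. ∎

**Theorem 6.3.** *There is an algorithm that converts a tile set $T$ into a knot $K$ such that $g_{st}(K)=g_{st}^{top}(K)=\sigma(K)/2$ if $T$ tiles the plane, and $g_{st}^{top}(K)>\sigma(K)/2$ otherwise. In each category, it is undecidable whether the stable four-genus of a knot equals half its signature.*

*Proof.* Take $K=K_x$, with $T'$ and $x$ as in Lemma 6.2. A diagram of $K$ can be computed from $T$, since $C_0$ is a fixed integer. We have $\sigma(K)=6|x|$, so the first statement follows from Theorem 6.1.

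Berger [1] proved that no algorithm decides whether a tile set tiles the plane. This gives the second statement. ∎

The theorem remains true if we allow only surfaces without local maxima. Indeed, suppose that $x\in\mathcal F(T')$ and fix $R$. Then $kx$ is a sum of count vectors of patches of size $R$, plus a nonnegative remainder bounded independently of $k$. Use Theorem 3.2 for the patches and Seifert surfaces for the remainder.

### 6.3. Two consequences

**Corollary 6.4.** *There is a knot $K$ such that $g_{st}(K)=g_{st}^{top}(K)$ and $g_4^{top}(kK)/k>g_{st}(K)$ for every $k\ge1$.*

*Proof.* By [1], there is a tile set $T$ that tiles the plane but has no doubly periodic tiling. Let $K=K_x$ be the knot of Theorem 6.3. Both stable genera equal $3|x|$.

If $g_4^{top}(kK)=3k|x|$, then Theorem 5.4 gives $\operatorname{def}(kx)=0$. This contradicts Lemma 6.2. ∎

**Corollary 6.5.** *There is a finite set of knots on whose span the unit ball of the stable four-genus is not a polyhedron, in either category.*

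*Proof.* If the ball on the span of the $K_t$ is a polyhedron, then Theorem 6.1 shows that $\mathcal F(T)$ is a polyhedral cone. It is enough to find a tile set for which it is not.

Take one tile for each $(h,v,d,d',c)\in\{0,1\}^5$ such that $h+v+d\ne2$ and $c+h-d\in\{0,1\}$. Give it the colors
$$\text{left }(h,d),\qquad\text{right }(h,d'),\qquad\text{bottom }(v,d',c),\qquad\text{top }(v,d,c+h-d).$$

In a tiling, $h$ is constant along rows, $v$ along columns, and $d$ along diagonals. Let $A_h,A_v,A_d\subset\mathbb Z$ index the rows, columns and diagonals on which these bits equal $1$. Any two of the conditions $i\in A_v$, $j\in A_h$, $i-j\in A_d$ imply the third.

If $A_h$ and $A_d$ are both nonempty, it follows that all three sets are cosets of a single subgroup $k\mathbb Z$. Every $k\ge1$ occurs. If $A_d$ is empty, then the counter $c$ forces $A_h$ to have at most one element.

So in every tiling, the densities of the events $h=1$ and $h=v=d=1$ form either the pair $(1/k,1/k^2)$ or the pair $(0,0)$. The section $|x|=1$ of $\mathcal F(T)$ therefore maps linearly onto the closed convex hull of these points. That set has infinitely many extreme points. ∎

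## 7. Problems

1. Is the smooth four-genus of a single knot computable? Is membership in the sets $\mathcal G_g(K_1,K_0)$ of [16] decidable? Our argument uses an unbounded number of summands.

2. Is there an algorithm that computes $g_{st}(K)$ to within a prescribed error? The gap in Theorem 6.3 depends on the size of the largest patch, so the theorem does not exclude this.

3. Can $g_{st}(K)$ be irrational? Theorem 6.1 identifies where the signature bound is sharp, but not the exact value elsewhere.

4. Which sublinear functions occur as $g_4(nK)-n\,g_{st}(K)$?
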